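\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\C}{\mathcal{C}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Chat}{\widehat{\mathcal{C}}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\rbar}{\overline{r}}
\newcommand{\abar}{\overline{a}}
\newcommand{\bbar}{\overline{b}}
\newcommand{\cbar}{\overline{c}}
\newcommand{\dbar}{\overline{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ot}{\otimes}
\DeclareMathOperator{\Bim}{Bim}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\id}{id}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
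\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{A bicommutant theorem for rigid $C^*$-tensor categories}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\C$ be a rigid $C^*$-tensor category represented by bimodules over an arbitrary von Neumann algebra. We prove the analogue of von Neumann's bicommutant theorem: the bicommutant $\C''$, in the sense of Henriques, is obtained from $\C$ by closing the morphism spaces weakly and adjoining direct sums and subobjects. The category may be infinite, its tensor unit may have any commutative algebra of endomorphisms, and the representation need not be full. In particular, the standard invariant of a finite index inclusion of properly infinite von Neumann algebras, with any depth and any centers, completes to a bicommutant category. The case of fully faithful representations of fusion categories is due to Henriques and Penneys \cite{HePe17}.
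\end{abstract}

\tableofcontents

\section{Introduction}

In \cite{vN30}, von Neumann proved that the bicommutant of a unital $*$-algebra of operators is its weak closure. Henriques \cite{Hen17a} proposed to move the notion of commutant one categorical level up, in order to describe the value of Chern--Simons theory on a point. The algebra $B(H)$ is replaced by the tensor category $\Bim(R)$ of bimodules over a von Neumann algebra $R$. The commutant $\T'$ of a tensor category $\T\to\Bim(R)$ consists of the bimodules equipped with a unitary half-braiding with $\T$. There is a comparison functor $\T\to\T''$, and $\T$ is called a bicommutant category when this functor is an equivalence. A half-braiding is a structure and not a property, so even the analogue of the identity $A'''=A'$ needs a proof. The basic problem is to find a counterpart of von Neumann's theorem, that is, to compute $\T''$ from $\T$.

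Henriques and Penneys \cite{HePe17} solved this problem for a unitary fusion category $\C$ with a fully faithful representation over a hyperfinite factor. They showed that $\C''$ is the category $\Hilb(\C)$ of Hilbert direct sums of objects of $\C$. See also \cite{HePe23}. Henriques \cite{Hen17b} showed that the solitons of a conformal net with finite index form a bicommutant category. Two older results have the same form. One is the double dual theorem for module categories over finite tensor categories \cite{Ost03}, \cite{EtOs04}. The other is the duality theory of discrete groups and discrete quantum groups \cite{Tat67}, \cite{Wor88}, \cite{Kus01}, which corresponds to $R=\CC$. To our knowledge, the problem has remained open for general rigid categories with infinitely many simple objects, such as the standard invariants of infinite depth subfactors, and for categories whose tensor unit has infinite-dimensional endomorphisms. In the first case there is no finite average over the simple objects. In the second case there may be no simple objects at all, and the standard solutions of the conjugate equations of \cite{LoRo97} are not defined.

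The second difficulty also arises in index theory. Longo \cite{Lon90} expressed the finite index conditional expectations of a subfactor through solutions of the conjugate equations. Giorgetti \cite{Gio22} extended this to von Neumann algebras with arbitrary centers. There, every solution defines an expectation, no preferred solution is needed, and the loops are central operators by which one divides inside the diagrams. This is the idea that we use.

In this work, we solve the bicommutant problem for all rigid $C^*$-tensor categories (Theorem \ref{thm:main}). For every von Neumann algebra $R$ and every unitary tensor functor $\C\to\Bim(R)$, the comparison functor induces an equivalence
\[
\Chat\simeq\C'',
\]
where $\Chat$ is the weak closure of $\C$, completed under direct sums and subobjects. It follows that $\C'\simeq\C'''$, and that $\C'$ and $\Chat$ have the same Drinfeld center up to reversing the braiding (Corollary \ref{cor:triple}). If the tensor unit is simple, then $\C''\simeq\Hilb(\C)$ in every representation (Corollary \ref{cor:simple}). The statement fails without rigidity (Remark \ref{rmk:nonrigid}).

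The proof uses arbitrary solutions of the conjugate equations to build conditional expectations from $\End(a\ot b)$ onto the algebra generated by $\End(a)$ and $\End(b)$, with a bimodule inserted between $a$ and $b$. These expectations dilate to objects of $\C'$. They then play the role that the Haar state plays in the Peter--Weyl theorem for compact quantum groups \cite{Wor87}. For simple tensor unit the dilations are known objects, see Remark \ref{rmk:induced}. The idea of testing an object of $\C''$ against the one built on the coarse bimodule comes from \cite{HePe17}.

The paper is organized as follows. In Section \ref{sec:commutants}, we define commutants and the completion $\Chat$.

In Section \ref{sec:expectations}, we construct the conditional expectations, characterize them by three identities (Proposition \ref{prop:E}), and prove that they are positive (Proposition \ref{prop:positive}).

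In Section \ref{sec:dilations}, we show that they are compressions of unitary half-braidings (Proposition \ref{prop:dilation}).

In Section \ref{sec:invariants}, we use these half-braidings to produce morphisms from the tensor unit to objects of $\C''$ (Proposition \ref{prop:invariant}).

In Section \ref{sec:main}, we prove the main theorem. In Section \ref{sec:inclusions}, we apply it to inclusions with finite index (Corollary \ref{cor:inclusions}).

\section{Commutants of tensor categories}\label{sec:commutants}

Let $R$ be a non-zero von Neumann algebra. Denote by $\Bim(R)$ the $W^*$-category \cite{GLR85} of normal Hilbert $R$-$R$ bimodules and bounded bimodule maps. It is a tensor category under Connes fusion \cite[App.\ V.B]{Con94}, with unit $\one=L^2R$ and $\End(\one)=Z(R)$. We write $XY$ for the fusion of two bimodules and $s\ot t$ for the fusion of two maps. When one-sided modules or other algebras are involved we write $\boxtimes$. Associators, unitors and the structure maps of tensor functors are suppressed, as coherence allows.

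A family of maps into $X$ is \textbf{total} if their ranges span a dense subspace of $X$. The operations $t\mapsto t\ot1_Y$ and $t\mapsto1_Y\ot t$ are normal. Hence they preserve direct sums, bounded strong limits and total families.

A $C^*$-tensor category $\C$ is \textbf{rigid} if for every object $c$ there are an object $\cbar$ and morphisms $r_c:\one\to\cbar c$, $\rbar_c:\one\to c\cbar$ solving the \textbf{conjugate equations} \cite{LoRo97}:
\begin{equation}\label{eq:conj}
(\rbar_c^*\ot1_c)(1_c\ot r_c)=1_c,\qquad (r_c^*\ot1_{\cbar})(1_{\cbar}\ot\rbar_c)=1_{\cbar}.
\end{equation}
We take $\C$ to be small, and we assume nothing about $\C(\one,\one)$. A \textbf{representation} of $\C$ is a unitary tensor functor $F:\C\to\Bim(R)$. It need not be full or faithful. We usually omit $F$ from the notation.

\begin{defi}[\cite{Hen17a}, \cite{HePe17}]
Let $\T\to\Bim(R)$ be a unitary tensor functor. A \textbf{half-braiding} on a bimodule $X$ is a family of unitary bimodule maps $e_{X,c}:Xc\to cX$, $c\in\T$, such that
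\begin{equation}\label{eq:half}
e_{X,d}(1_X\ot t)=(t\ot1_X)e_{X,c},\qquad e_{X,cd}=(1_c\ot e_{X,d})(e_{X,c}\ot1_d)
\end{equation}
for all $c,d\in\T$ and $t\in\T(c,d)$. The \textbf{commutant} $\T'$ is the category of bimodules with a half-braiding. Its morphisms are the bimodule maps $t:X\to W$ with $e_{W,c}(t\ot1_c)=(1_c\ot t)e_{X,c}$ for all $c$. Its tensor product is given by $e_{XW,c}=(e_{X,c}\ot1_W)(1_X\ot e_{W,c})$.
\end{defi}

The second identity in \eqref{eq:half} forces $e_{X,\one}=1_X$. The commutant is a $W^*$-tensor category with direct sums and subobjects, and it has a forgetful functor to $\Bim(R)$. So one can form the \textbf{bicommutant} $\T''=(\T')'$. We denote the half-braiding of $Y\in\T''$ by $\sigma_{Y,X}:YX\to XY$, $X\in\T'$. The \textbf{comparison functor} $\T\to\T''$ equips $c\in\T$ with $\sigma_{c,X}:=e_{X,c}^*$. If it is an equivalence, we call $\T$ a \textbf{bicommutant category}.

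\begin{defi}
Let $F:\C\to\Bim(R)$ be a representation. The \textbf{weak closure} $\C^w$ has as objects the formal finite direct sums of objects of $\C$. Its morphisms are the matrices with entries in the ultraweak closures of the spaces $F(\C(c,d))$.

The \textbf{completion} $\Chat$ has as objects the pairs $((c_i)_{i\in I},p)$, where the $c_i$ are objects of $\C^w$ and $p$ is a projection in $\End(\bigoplus_ic_i)$ with matrix entries in $\C^w$. A morphism from $((c_i),p)$ to $((d_j),q)$ is a bounded bimodule map $t=qtp$ with matrix entries in $\C^w$.
\end{defi}

Composition and fusion of maps are separately ultraweakly continuous, so $\C^w$ and $\Chat$ are tensor categories. The second is represented by $((c_i),p)\mapsto p\bigoplus_ic_i$. See \cite{HNP24} for completions of $W^*$-categories in general.

\begin{lem}\label{lem:extend}
Restriction of half-braidings identifies $\Chat'$ and $(\C^w)'$ with $\C'$. In particular, the comparison functor extends to a unitary tensor functor $\Phi:\Chat\to\C''$.
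\end{lem}

\begin{proof}
Let $X\in\C'$. The first identity in \eqref{eq:half} passes to ultraweak limits of $t$. Hence the unitaries $\bigoplus_ie_{X,c_i}$ intertwine $1_X\ot t$ with $t\ot1_X$ for every bounded matrix $t$ with entries in $\C^w$. Compressing them by the projections $p$ gives a half-braiding with $\Chat$. By naturality it is the only extension of $e_X$, and morphisms of $\C'$ commute with it.
\end{proof}

From now on $\C$ is a rigid $C^*$-tensor category with a fixed representation. In Sections \ref{sec:expectations}--\ref{sec:invariants} we replace $\C$ by $\C^w$, which is again rigid. Thus $\C$ has finite direct sums, and $\C(c,d)$ is an ultraweakly closed space of bimodule maps. We set
\[
Z:=\C(\one,\one).
\]
This is a unital von Neumann subalgebra of $Z(R)$, possibly a proper one.

\section{Conditional expectations from the conjugate equations}\label{sec:expectations}

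In this section, we construct maps that separate the two tensor factors of a morphism $ab\to a'b'$, so that a bimodule can be inserted between them.

\begin{defi}
A bimodule $\Lambda$ is \textbf{$Z$-central} if $z\ot1_\Lambda=1_\Lambda\ot z$ for all $z\in Z$.
\end{defi}

Direct sums and products of $Z$-central bimodules are $Z$-central. Every object of $\C'$ is $Z$-central, by \eqref{eq:half} with $c=d=\one$. The objects of $\C$ need not be.

For $c\in\C$, a \textbf{basis} of $\C(\one,c)$ is a maximal family of non-zero partial isometries $v_\alpha\in\C(\one,c)$ with mutually orthogonal ranges. Put $\pi_c:=\sum_\alpha v_\alpha v_\alpha^*\in\C(c,c)$. Then $\pi_cv=v$ for all $v\in\C(\one,c)$, since otherwise the polar decomposition of $(1-\pi_c)v$ would enlarge the family. So $\pi_c$ is the projection onto the closed span of the ranges of all such $v$.

For a $Z$-central bimodule $\Lambda$, define
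\begin{equation}\label{eq:h}
h_c=h_c^\Lambda:=\sum_\alpha(v_\alpha\ot1_\Lambda)(1_\Lambda\ot v_\alpha^*):\ \Lambda c\to c\Lambda.
\end{equation}

\begin{lem}\label{lem:h}
The sum \eqref{eq:h} converges strongly to a partial isometry, with initial projection $1_\Lambda\ot\pi_c$ and final projection $\pi_c\ot1_\Lambda$. It does not depend on the basis, and $h_\one=1_\Lambda$. For $v\in\C(\one,c)$ and $y\in\C(\one,cd)$,
\begin{gather}
h_c(1_\Lambda\ot v)=v\ot1_\Lambda,\qquad h_c^*(v\ot1_\Lambda)=1_\Lambda\ot v,\label{eq:hv}\\
(h_c\ot1_d)(1_\Lambda\ot y)=(1_c\ot h_d^*)(y\ot1_\Lambda).\label{eq:hy}
\end{gather}
\end{lem}

\begin{proof}
Since $v_\alpha^*v_\alpha\in Z$ and $\Lambda$ is $Z$-central, the summands are partial isometries with initial projections $1_\Lambda\ot v_\alpha v_\alpha^*$ and final projections $v_\alpha v_\alpha^*\ot1_\Lambda$. This proves the first statement. Moving $v_\alpha^*v\in Z$ across $\Lambda$ gives $h_c(1_\Lambda\ot v)=\pi_cv\ot1_\Lambda=v\ot1_\Lambda$, hence \eqref{eq:hv}. This identity and the initial projection determine $h_c$.

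Put $y_\alpha:=(v_\alpha^*\ot1_d)y\in\C(\one,d)$. Then $(\pi_c\ot1_d)y=\sum_\alpha v_\alpha\ot y_\alpha$, and this is fixed by $1_c\ot\pi_d$. By symmetry, $(1_c\ot\pi_d)y$ is fixed by $\pi_c\ot1_d$. Therefore
\[
(1_c\ot\pi_d)y=(\pi_c\ot\pi_d)y=\sum_\alpha v_\alpha\ot y_\alpha.
\]
As $h_d^*=h_d^*(\pi_d\ot1_\Lambda)$, the right hand side of \eqref{eq:hy} equals $\sum_\alpha v_\alpha\ot1_\Lambda\ot y_\alpha$ by \eqref{eq:hv}. So does the left hand side, by \eqref{eq:h}.
\end{proof}

We write $x:a|b\to a'|b'$ for a morphism $x\in\C(ab,a'b')$ together with the indicated factorizations of its source and target.

\begin{prop}\label{prop:E}
Let $\Lambda$ be $Z$-central. There is a unique family of linear maps $E=E_\Lambda$, assigning to each $x:a|b\to a'|b'$ a bimodule map $E(x):a\Lambda b\to a'\Lambda b'$, such that:
\begin{itemize}
\item[$(E1)$] $E\big((t'\ot s')x(t\ot s)\big)=(t'\ot1_\Lambda\ot s')E(x)(t\ot1_\Lambda\ot s)$, for morphisms $t,t'$ of $\C$ acting to the left of the bar and $s,s'$ acting to its right.
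\item[$(E2)$] $E(1_c\ot x\ot1_d)=1_c\ot E(x)\ot1_d$, where $1_c\ot x\ot1_d:ca|bd\to ca'|b'd$.
\item[$(E3)$] $E(1_c)=h_c$ for $1_c:\one|c\to c|\one$.
\end{itemize}
Moreover, $E(x^*)=E(x)^*$.
\end{prop}

\begin{proof}
Choose any solutions of \eqref{eq:conj} for $a$ and for $b$, and put
\[
x^L:=(1_{\abar}\ot x)(r_a\ot1_b):b\to\abar a'b',\qquad
x^R:=(x\ot1_{\bbar})(1_a\ot\rbar_b):a\to a'b'\bbar.
\]
By \eqref{eq:conj}, $x$ is the composition
\[
a|b\xrightarrow{\ 1_a\ot x^L\ }a|\abar a'b'\xrightarrow{\ 1\ }a\abar a'|b'\xrightarrow{\ \rbar_a^*\ot1_{a'}\ot1_{b'}\ }a'|b'.
\]
Hence $(E1)$--$(E3)$ force $E(x)$ to be
\begin{equation}\label{eq:EL}
E^L(x):=(\rbar_a^*\ot1_{a'\Lambda b'})(1_a\ot h_{\abar a'}\ot1_{b'})(1_{a\Lambda}\ot x^L).
\end{equation}
This proves uniqueness. For existence, consider also
\[
E^R(x):=(1_{a'\Lambda b'}\ot r_b^*)(1_{a'}\ot h^*_{b'\bbar}\ot1_b)(x^R\ot1_{\Lambda b}).
\]
Let $y:=(1_{\abar}\ot x\ot1_{\bbar})(r_a\ot\rbar_b)\in\C(\one,cd)$, where $c=\abar a'$ and $d=b'\bbar$. By \eqref{eq:conj},
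\[
x^L=(1_{\abar a'b'}\ot r_b^*)(y\ot1_b),\qquad x^R=(\rbar_a^*\ot1_{a'b'\bbar})(1_a\ot y).
\]
So $E^L(x)$ and $E^R(x)$ are both of the form $(\rbar_a^*\ot1_{a'\Lambda b'}\ot r_b^*)(1_a\ot\widetilde y\ot1_b)$. Here $\widetilde y$ is the left hand side of \eqref{eq:hy} in the first case, and the right hand side in the second. Thus $E^L(x)=E^R(x)$. The first expression does not involve the solution for $b$, and the second does not involve the solution for $a$. The common value $E(x)$ is therefore independent of both.

The formula $E^L$ gives $(E1)$ for $s,s'$ and $(E2)$ for $1_d$. The formula $E^R$ gives $(E1)$ for $t,t'$ and $(E2)$ for $1_c$. Taking the trivial solution for $a=\one$ in $E^L$ gives $(E3)$.

Taking the trivial solution for $b=\one$ in $E^R$ gives $E(1_c)=h_c^*$ for $1_c:c|\one\to\one|c$. It follows that the family $x\mapsto E(x^*)^*$ also satisfies $(E1)$--$(E3)$. By uniqueness it equals $E$.
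\end{proof}

\begin{prop}\label{prop:positive}
Let $f_k\in\C(a_kb_k,d)$ for $k=1,\dots,n$. Then the matrix $[E(f_k^*f_l)]_{k,l}$ is a positive operator on $\bigoplus_ka_k\Lambda b_k$.
\end{prop}

\begin{proof}
Let $u_k:a_k\to a:=\bigoplus_la_l$ and $w_k:b_k\to b:=\bigoplus_lb_l$ be the inclusions, and put $f:=\sum_kf_k(u_k^*\ot w_k^*)$. By $(E1)$, the matrix is a compression of $E(f^*f)$. So we may take $n=1$. Next, $f=(\eps\ot1_d)(1_{ab}\ot r_d)$ with $\eps:=\rbar_d^*(f\ot1_{\dbar})\in\C(ab\dbar,\one)$. By $(E1)$ and $(E2)$,
\[
E(f^*f)=(1_{a\Lambda b}\ot r_d^*)\big(E(\eps^*\eps)\ot1_d\big)(1_{a\Lambda b}\ot r_d).
\]
Renaming $b\dbar$ as $b$, it remains to show that $G:=E(\eps^*\eps)\geq0$ for $\eps\in\C(ab,\one)$.

The morphism $\eps^*\eps$ is the composition
\[
a|b\xrightarrow{\ 1_{ab}\ot\eps^*\ }a|bab\xrightarrow{\ 1\ }aba|b\xrightarrow{\ \eps\ot1_{ab}\ }a|b.
\]
Let $(v_\alpha)$ be a basis of $\C(\one,ba)$, and put
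\[
t_\alpha:=(\eps\ot1_a)(1_a\ot v_\alpha)\in\C(a,a),\qquad s_\alpha:=(v_\alpha^*\ot1_b)(1_b\ot\eps^*)\in\C(b,b).
\]
By $(E1)$--$(E3)$ and \eqref{eq:h}, we have the strongly convergent expansion
\[
G=(\eps\ot1_{a\Lambda b})(1_a\ot h_{ba}\ot1_b)(1_{a\Lambda b}\ot\eps^*)=\sum_\alpha t_\alpha\ot1_\Lambda\ot s_\alpha.
\]
Observe that
\[
(1_a\ot s_\alpha)\eps^*=(1_a\ot v_\alpha^*\ot1_b)(\eps^*\ot\eps^*)=(t_\alpha^*\ot1_b)\eps^*.
\]
Using $(E1)$ twice, we get $(t_\alpha\ot1_\Lambda\ot s_\alpha)G=(t_\alpha t_\alpha^*\ot1_{\Lambda b})G$. Summing over $\alpha$ gives
\begin{equation}\label{eq:Jones}
G^2=\kappa G,\qquad\kappa:=\big((\eps\ot1_a)(1_a\ot\pi_{ba})(\eps^*\ot1_a)\big)\ot1_{\Lambda b}\geq0.
\end{equation}
By Proposition \ref{prop:E}, $G$ is self-adjoint. So $\kappa G$ is self-adjoint, and $\kappa$ commutes with $G$. Let $q$ be the spectral projection of $G$ for $(-\infty,0)$. Then $0\leq G^2q=\kappa Gq\leq0$, hence $Gq=0$ and $G\geq0$.
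\end{proof}

\begin{rmk}
For $\Lambda=\one$ we have $h_c=\pi_c$. Then $E$ is a normal conditional expectation of $\C(ab,ab)$ onto the von Neumann algebra generated by the operators $t\ot s$. Suppose that $r_a^*r_a$ is invertible and that $\C(\one,\abar a)=r_aZ$. Then \eqref{eq:EL} becomes
\[
E(x)=1_a\ot\Big(\big((r_a^*r_a)^{-1}r_a^*\ot1_b\big)(1_{\abar}\ot x)(r_a\ot1_b)\Big),
\]
which has the form of the expectation in \cite[Thm.\ 6.6]{Gio22}. In general, inserting $\pi_{\abar a}$ replaces the division by the loop $r_a^*r_a$.
\end{rmk}

\section{Expectations are compressions of half-braidings}\label{sec:dilations}

In this section, we apply a Stinespring construction to $E_\Lambda$, and we show that the resulting bimodule belongs to $\C'$.

\begin{defi}
A \textbf{dilation} of a $Z$-central bimodule $\Lambda$ is a pair $(X,k)$, where $X\in\C'$ and $k:\Lambda\to X$ is a bimodule map, such that
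\begin{equation}\label{eq:dilation}
(1_c\ot k^*)\,e_{X,c}\,(k\ot1_c)=h_c^\Lambda\qquad\text{for all }c\in\C.
\end{equation}
\end{defi}

Taking $c=\one$ shows that $k$ is an isometry.

\begin{prop}\label{prop:dilation}
Every $Z$-central bimodule $\Lambda$ has a dilation $(\Delta,j)$ with the following properties.
\begin{itemize}
\item[$(i)$] The maps
\begin{equation}\label{eq:generators}
(f\ot1_\Delta)(1_a\ot e_{\Delta,b})(1_a\ot j\ot1_b):a\Lambda b\to\Delta,
\end{equation}
where $a,b\in\C$ and $f\in\C(ab,\one)$, form a total family.
\item[$(ii)$] For every dilation $(X,k)$ of $\Lambda$, there is an isometry $V\in\C'(\Delta,X)$ with $Vj=k$.
\end{itemize}
\end{prop}

\begin{proof}
Fix $d\in\C$. Form the algebraic direct sum of the Hilbert spaces $a\Lambda b$, over all triples $(a,b,f)$ with $f\in\C(ab,d)$. By Proposition \ref{prop:positive}, the operators $E(g^*f)$ define a positive sesquilinear form on it. Let $\Delta_d$ be the separated completion. It comes with a total family of bounded maps $J_f:a\Lambda b\to\Delta_d$ such that
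\begin{equation}\label{eq:gram}
J_g^*J_f=E(g^*f).
\end{equation}
We suppress $a$ and $b$ from the notation $J_f$. The two actions of $R$ commute with the positive matrices defining the form. So they extend to bounded actions on $\Delta_d$, which are normal by \eqref{eq:gram}. Thus $\Delta_d$ is a bimodule and the $J_f$ are bimodule maps. By $(E1)$,
\begin{equation}\label{eq:Jnatural}
J_{f(t\ot s)}=J_f(t\ot1_\Lambda\ot s),
\end{equation}
since the two sides agree after composing with every $J_g^*$.

By $(E2)$, there are isometric bimodule maps
\begin{align*}
\rho_{c,d}&:\Delta_c\,d\to\Delta_{cd},&\rho_{c,d}(J_f\ot1_d)&=J_{f\ot1_d},\\
\lambda_{c,d}&:c\,\Delta_d\to\Delta_{cd},&\lambda_{c,d}(1_c\ot J_f)&=J_{1_c\ot f}.
\end{align*}
By \eqref{eq:conj}, every $g\in\C(ab,cd)$ can be written as
\begin{equation}\label{eq:bend}
g=(f\ot1_d)(1_{ab}\ot r_d)=(1_c\ot f')(\rbar_c\ot1_{ab}),
\end{equation}
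with $f\in\C(ab\dbar,c)$ and $f'\in\C(\cbar ab,d)$. By \eqref{eq:Jnatural}, the range of $J_g$ therefore lies in the ranges of both isometries. Hence $\rho_{c,d}$ and $\lambda_{c,d}$ are unitary. Put
\[
\Delta:=\Delta_\one,\qquad\rho_c:=\rho_{\one,c},\qquad\lambda_c:=\lambda_{c,\one},\qquad e_c:=\lambda_c^*\rho_c:\Delta c\to c\Delta.
\]

We check that $e$ is a half-braiding. Let $t\in\C(c,d)$ and $g\in\C(ab,c)$. We claim that
\begin{equation}\label{eq:push}
\rho_d(1_\Delta\ot t)\rho_c^*J_g=J_{tg}=\lambda_d(t\ot1_\Delta)\lambda_c^*J_g.
\end{equation}
Write $g=(f\ot1_c)(1_{ab}\ot r_c)$ as in \eqref{eq:bend}, with $f\in\C(ab\cbar,\one)$. Then $\rho_c^*J_g=(J_f\ot1_c)(1_{a\Lambda b}\ot r_c)$. So the left hand side of \eqref{eq:push} is
\[
J_{f\ot1_d}\big(1_{a\Lambda b}\ot(1_{\cbar}\ot t)r_c\big)=J_{tg},
\]
by \eqref{eq:Jnatural}. The other equality follows in the same way from the second expression in \eqref{eq:bend}. Now \eqref{eq:push} gives $e_d(1_\Delta\ot t)=(t\ot1_\Delta)e_c$.

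Evaluating on the total families $J_f\ot1_{cd}$, $1_{cd}\ot J_f$ and $1_c\ot J_f\ot1_d$, we find
\begin{equation}\label{eq:assoc}
\rho_{cd}=\rho_{c,d}(\rho_c\ot1_d),\quad\lambda_{cd}=\lambda_{c,d}(1_c\ot\lambda_d),\quad\rho_{c,d}(\lambda_c\ot1_d)=\lambda_{c,d}(1_c\ot\rho_d).
\end{equation}
Consequently,
\[
e_{cd}=(1_c\ot\lambda_d^*)\lambda_{c,d}^*\rho_{c,d}(\rho_c\ot1_d)=(1_c\ot\lambda_d^*\rho_d)(\lambda_c^*\rho_c\ot1_d)=(1_c\ot e_d)(e_c\ot1_d).
\]
So $\Delta\in\C'$. Let $j:\Lambda\to\Delta$ be the map $J_f$ of the triple $(\one,\one,1_\one)$. Then $\rho_c(j\ot1_c)$ and $\lambda_c(1_c\ot j)$ are the maps of the triples $(\one,c,1_c)$ and $(c,\one,1_c)$. By \eqref{eq:gram} and $(E3)$, the pair $(\Delta,j)$ is a dilation.

For $(i)$, note that \eqref{eq:assoc} gives
\[
\lambda_{ab}(1_a\ot e_b)(1_a\ot j\ot1_b)=\lambda_{a,b}\big(1_a\ot\rho_b(j\ot1_b)\big),
\]
which is the map of the triple $(a,b,1_{ab})$. By \eqref{eq:push}, the map \eqref{eq:generators} is therefore $J_f$.

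For $(ii)$, put $K_{a,b}:=(e_{X,a}^*\ot1_b)(1_a\ot k\ot1_b):a\Lambda b\to Xab$. Consider the family
\[
x\longmapsto K_{a',b'}^*(1_X\ot x)K_{a,b}.
\]
It satisfies $(E1)$ by the first identity in \eqref{eq:half}, $(E2)$ by the second, and $(E3)$ by \eqref{eq:dilation}. By the uniqueness in Proposition \ref{prop:E}, it equals $E$. Hence there are isometric bimodule maps $V_d:\Delta_d\to Xd$ with $V_dJ_f=(1_X\ot f)K_{a,b}$. Put $V:=V_\one$, so that $Vj=k$. We have
\[
K_{a,bd}=K_{a,b}\ot1_d,\qquad K_{da,b}=(e_{X,d}^*\ot1_{ab})(1_d\ot K_{a,b}).
\]
These identities give $V_d\rho_d=V\ot1_d$ and $V_d\lambda_d=e_{X,d}^*(1_d\ot V)$. Therefore $e_{X,d}(V\ot1_d)=(1_d\ot V)e_d$, that is, $V\in\C'(\Delta,X)$.
\end{proof}

\begin{rmk}\label{rmk:induced}
If the tensor unit is simple, $\Delta$ corresponds to the familiar induced object $\bigoplus_cc\Lambda\cbar$, where $c$ runs over the simple objects. This object underlies the Longo--Rehren inclusion and the induction to the Drinfeld center \cite{LoRe95}, \cite{Izu00}, \cite{Mue03}, and it is used in \cite{HePe17}. For infinite categories see \cite{NeYa16}, \cite{PoVa15}. The construction above needs neither simple objects nor dimensions.
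\end{rmk}

\section{Invariants of objects in the bicommutant}\label{sec:invariants}

In this section, we compress the half-braiding of $Y\in\C''$ along dilations. This is the counterpart of integrating a representation against the Haar state.

\begin{defi}
Let $Y\in\C''$, let $\Lambda$ be $Z$-central, and let $(X,k)$ be a dilation of $\Lambda$. The \textbf{average} of $Y$ at $\Lambda$ is
\[
P^Y_\Lambda:=(k^*\ot1_Y)\,\sigma_{Y,X}\,(1_Y\ot k):\ Y\Lambda\to\Lambda Y.
\]
\end{defi}

By Proposition \ref{prop:dilation}$(ii)$ and the naturality of $\sigma_Y$, the average does not depend on the dilation.

\begin{lem}\label{lem:average}
Let $t:\Lambda\to\Lambda'$ be any bimodule map between $Z$-central bimodules, and let $W\in\C'$. Then
\begin{align}
P^Y_{\Lambda'}(1_Y\ot t)&=(t\ot1_Y)P^Y_\Lambda,\label{eq:Pnatural}\\
P^Y_{\Lambda W}&=(1_\Lambda\ot\sigma_{Y,W})(P^Y_\Lambda\ot1_W).\label{eq:Pinvariant}
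\end{align}
\end{lem}

\begin{proof}
By \eqref{eq:h}, $h_c^{\Lambda'}(t\ot1_c)=(1_c\ot t)h_c^\Lambda$. So if $t$ is an isometry and $(X,k)$ is a dilation of $\Lambda'$, then $(X,kt)$ is a dilation of $\Lambda$. It follows that
\begin{equation}\label{eq:compress}
(t^*\ot1_Y)P^Y_{\Lambda'}(1_Y\ot t)=P^Y_\Lambda\qquad\text{for isometries }t.
\end{equation}
This proves \eqref{eq:Pnatural} for unitaries in $\End(\Lambda)$, and hence for all of $\End(\Lambda)$ by linearity. For general $t$, view $t$ as an off-diagonal endomorphism of $\Lambda\oplus\Lambda'$, and apply \eqref{eq:compress} to the two inclusions.

Now let $(X,k)$ be a dilation of $\Lambda$. We have $(v_\alpha^*\ot1_W)e_{W,c}=1_W\ot v_\alpha^*$ by \eqref{eq:half}. Therefore
\[
(1_c\ot k^*\ot1_W)\,e_{XW,c}\,(k\ot1_{Wc})=(h_c^\Lambda\ot1_W)(1_\Lambda\ot e_{W,c})=h_c^{\Lambda W}.
\]
So $(XW,k\ot1_W)$ is a dilation of $\Lambda W$. Computing $P^Y_{\Lambda W}$ with it, and using $\sigma_{Y,XW}=(1_X\ot\sigma_{Y,W})(\sigma_{Y,X}\ot1_W)$, we obtain \eqref{eq:Pinvariant}.
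\end{proof}

We now choose $\Lambda$. Let $K$ denote $L^2R$ regarded as an $R$-$Z$ bimodule. Since $Z\subset Z(R)$, every normal right $R$-module $H$ is a $Z$-$R$ bimodule, with $z\eta:=\eta z$. Put
\[
\Lambda(H):=K\boxtimes_ZH,\qquad\Lambda_0:=\Lambda(L^2R)=L^2R\boxtimes_ZL^2R.
\]
These $R$-$R$ bimodules are $Z$-central. If $W$ is $Z$-central, then $\Lambda(H)W=\Lambda(H\boxtimes_RW)$. For $Z=\CC$, the bimodule $\Lambda_0$ is the coarse bimodule.

\begin{lem}\label{lem:coarse}
\hfill
\begin{itemize}
\item[$(i)$] If $t$ is a bimodule map and $t\ot1_{\Lambda_0}=0$, then $t=0$.
\item[$(ii)$] If $z\in Z(R)$ and $z\ot1_{\Lambda_0}=1_{\Lambda_0}\ot z$, then $z\in Z$.
\end{itemize}
\end{lem}

\begin{proof}
$(i)$ We have $t\ot1_{\Lambda_0}=t\boxtimes_Z1_{L^2R}$. As $Z$ acts faithfully on $L^2R$, the module $L^2Z$ embeds in a multiple of $L^2R$. Hence $t=t\boxtimes_Z1_{L^2Z}=0$.

$(ii)$ Let $\beta:L^2Z\to K$ be bounded and $Z$-linear. Compressing the hypothesis by $\beta\boxtimes_Z1:L^2R\to\Lambda_0$ gives $(\beta^*\beta)z=\beta^*z\beta\in Z$. Take a maximal family of such $\beta_i$ that are non-zero partial isometries with mutually orthogonal initial projections. Since $Z$ acts faithfully on $K$, we have $\sum_i\beta_i^*\beta_i=1$. So $z=\sum_i(\beta_i^*\beta_i)z\in Z$.
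\end{proof}

\begin{prop}\label{prop:invariant}
Let $Y\in\C''$. If $P^Y_{\Lambda_0}\neq0$, then $\C''(\one,Y)\neq0$.
\end{prop}

\begin{proof}
Let $\xi:L^2Z\to Y\boxtimes_RK$ and $\beta:L^2Z\to K$ be bounded right $Z$-linear maps. For a right $R$-module $H$, define the right $R$-linear map
\[
n_H:=(\beta^*\boxtimes_Z1_{H\boxtimes_RY})\,P^Y_{\Lambda(H)}\,(\xi\boxtimes_Z1_H):\ H\to H\boxtimes_RY.
\]
The maps $\xi$ form a total family, and so do the maps $\beta$. We can therefore choose them so that $v:=n_{L^2R}:L^2R\to Y$ is non-zero.

By \eqref{eq:Pnatural}, $n_H$ is natural with respect to all bounded right $R$-linear maps. Naturality for the left multiplications on $L^2R$ shows that $v$ is a bimodule map. Naturality for a right $R$-linear map $\eta:L^2R\to H$ gives
\[
n_H\eta=(\eta\boxtimes1_Y)v=(1_H\boxtimes v)\eta.
\]
Such maps $\eta$ form a total family, so $n_H=1_H\boxtimes v$ for every $H$; cf.\ \cite{Rie74}.

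Let $W\in\C'$, and apply \eqref{eq:Pinvariant} with $\Lambda=\Lambda_0$. Since $\Lambda_0W=\Lambda(W)$, we obtain $n_W=\sigma_{Y,W}(v\ot1_W)$. Thus $1_W\ot v=\sigma_{Y,W}(v\ot1_W)$ for all $W\in\C'$. This says that $v\in\C''(\one,Y)$.
\end{proof}

\section{The bicommutant is the completion}\label{sec:main}

In this section, we prove the main theorem. It extends the theorem of Henriques and Penneys \cite{HePe17} from fully faithful representations of fusion categories to all representations of all rigid categories.

\begin{thm}\label{thm:main}
Let $R$ be a von Neumann algebra, let $\C$ be a rigid $C^*$-tensor category, and let $F:\C\to\Bim(R)$ be a unitary tensor functor. Then:
\begin{itemize}
\item[$(i)$] For all $c,d\in\C$, the space $\C''(c,d)$ is the ultraweak closure of $F(\C(c,d))$.
\item[$(ii)$] Every object of $\C''$ is a direct sum of subobjects of objects of $\C$.
\end{itemize}
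In particular, $\Phi:\Chat\to\C''$ is a unitary tensor equivalence, and $\Chat$ is a bicommutant category.
\end{thm}

\begin{proof}
By Lemma \ref{lem:extend}, we may replace $\C$ by $\C^w$, and we have $\C(c,d)\subset\C''(c,d)$. Write $\Lambda:=\Lambda_0$, and let $(\Delta,j)$ be its dilation from Proposition \ref{prop:dilation}.

$(i)$ First let $t\in\C''(\one,c)$. Then $e_{\Delta,c}(1_\Delta\ot t)=t\ot1_\Delta$. Compressing by $j$ gives
\begin{equation}\label{eq:fixed}
h_c(1_\Lambda\ot t)=t\ot1_\Lambda.
\end{equation}
The final projection of $h_c$ is $\pi_c\ot1_\Lambda$. So $t=\pi_ct$ by Lemma \ref{lem:coarse}$(i)$. Let $(v_\alpha)$ be a basis of $\C(\one,c)$, and put $z_\alpha:=v_\alpha^*t\in Z(R)$. By \eqref{eq:fixed} and \eqref{eq:hv},
\[
z_\alpha\ot1_\Lambda=(v_\alpha^*\ot1_\Lambda)h_c(1_\Lambda\ot t)=1_\Lambda\ot z_\alpha.
\]
Hence $z_\alpha\in Z$ by Lemma \ref{lem:coarse}$(ii)$, and $t=\sum_\alpha v_\alpha z_\alpha\in\C(\one,c)$.

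For general $t\in\C''(c,d)$, the morphism $t':=(t\ot1_{\cbar})\rbar_c$ lies in $\C''(\one,d\cbar)=\C(\one,d\cbar)$. So $t=(1_d\ot r_c^*)(t'\ot1_c)$ lies in $\C(c,d)$.

$(ii)$ Let $Y\in\C''$ be non-zero. We show that it receives a non-zero morphism from an object of $\C$. By Lemma \ref{lem:coarse}$(i)$, $Y\Lambda\neq0$. So the isometry
\[
\sigma_{Y,\Delta}(1_Y\ot j):Y\Lambda\to\Delta Y
\]
is non-zero. By Proposition \ref{prop:dilation}$(i)$, there are $a,b\in\C$ and $f\in\C(ab,\one)$ such that the map $J$ given by \eqref{eq:generators} satisfies
\[
(J^*\ot1_Y)\,\sigma_{Y,\Delta}(1_Y\ot j)\neq0.
\]
The object $bY\in\C''$ has half-braiding $\sigma_{bY,\Delta}=(e_{\Delta,b}^*\ot1_Y)(1_b\ot\sigma_{Y,\Delta})$. Therefore
\begin{align*}
(J^*\ot1_Y)\,\sigma_{Y,\Delta}(1_Y\ot j)
&=(1_a\ot j^*\ot1_{bY})(1_a\ot\sigma_{bY,\Delta})(1_{abY}\ot j)(f^*\ot1_{Y\Lambda})\\
&=(1_a\ot P^{bY}_\Lambda)(f^*\ot1_{Y\Lambda}).
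\end{align*}
Thus $P^{bY}_\Lambda\neq0$, and Proposition \ref{prop:invariant} provides a non-zero $v\in\C''(\one,bY)$. The morphism
\[
w:=(r_b^*\ot1_Y)(1_{\bbar}\ot v)\in\C''(\bbar,Y)
\]
is non-zero, because $v=(1_b\ot w)\rbar_b$.

Now take a maximal family of non-zero partial isometries $w_i\in\C''(c_i,Y)$, with $c_i\in\C$ and with mutually orthogonal ranges. Suppose that the subobject $(1-\sum_iw_iw_i^*)Y$ is non-zero. Then the previous paragraph and polar decomposition in $\C''$ enlarge the family, a contradiction. Hence $Y\cong\bigoplus_ip_ic_i$ in $\C''$, where $p_i:=w_i^*w_i$. By $(i)$, $p_i\in\C(c_i,c_i)$.

Finally, a bimodule map between direct sums belongs to $\C''$ exactly when all its matrix entries do. So $\Phi$ is fully faithful by $(i)$, and it is unitarily essentially surjective by $(ii)$. By Lemma \ref{lem:extend}, $\Phi$ is the comparison functor of $\Chat$.
\end{proof}

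\begin{rmk}\label{rmk:conventions}
In \cite{Hen17a} and \cite{HePe17}, $R$ is a hyperfinite factor, all bimodules are separable, and the representation is compatible with complex conjugation. Conjugation plays no role in deciding whether the comparison functor is an equivalence.

As for separability, suppose that $R$ has separable predual, that $\C$ has countably many isomorphism classes of objects, and that these act by separable bimodules. Every $f\in\C(ab,\one)$ has the form $\rbar_a^*(1_a\ot s)$. So by \eqref{eq:Jnatural}, $\Delta$ is spanned by the ranges of countably many maps $J_{\rbar_a^*}$, and it is separable whenever $\Lambda$ is. The proof then uses only separable modules. Hence Theorem \ref{thm:main} also holds in the separable setting, with countable direct sums in $\Chat$.
\end{rmk}

If $\C(\one,\one)=\CC$ and $\C$ has subobjects, then $\C$ is semisimple with finite-dimensional morphism spaces \cite{LoRo97}. Denote by $\Hilb(\C)$ the category of formal sums $\bigoplus_cc\ot H_c$, where $c$ runs over the classes of simple objects and the $H_c$ are Hilbert spaces.

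\begin{cor}\label{cor:simple}
Let $\C$ be a rigid $C^*$-tensor category with simple unit and subobjects. Then $\C''\simeq\Hilb(\C)$ for every representation of $\C$, over any non-zero von Neumann algebra.
\end{cor}

\begin{proof}
The functor $F$ is faithful. Indeed, let $F(t)=0$ with $t\in\C(c,d)$, and put $v:=(t\ot1_{\cbar})\rbar_c$. The scalar $v^*v$ is annihilated by $F$, so $v=0$, and $t=0$ by \eqref{eq:conj}. Finite-dimensional spaces are ultraweakly closed. Thus $\Chat\simeq\Hilb(\C)$.
\end{proof}

We write $\mathcal{Z}(\T)$ for the unitary Drinfeld center of $\T$. The next statements are formal consequences of the bicommutant property, as in \cite{Hen17a}, \cite{HePe17}.

\begin{cor}\label{cor:triple}
In the assumptions of Theorem \ref{thm:main}, the commutant $\C'$ is a bicommutant category. Moreover, $\mathcal{Z}(\C')$ is equivalent to $\mathcal{Z}(\Chat)$ with the reversed braiding.
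\end{cor}

\begin{proof}
By Theorem \ref{thm:main} and Lemma \ref{lem:extend}, restriction of half-braidings $\C'''\to\C'$ is an equivalence. Its composition with the comparison functor $\C'\to\C'''$ is the identity. This proves the first statement.

An object of $\mathcal{Z}(\C')$ is a bimodule $X$ with a half-braiding $e$ with $\C$ and a half-braiding $\sigma$ with $\C'$, such that every $\sigma_W$ is a morphism in $\C'$. This condition reads
\[
(1_c\ot\sigma_W)(e_c\ot1_W)(1_X\ot e_{W,c})=(e_{W,c}\ot1_X)(1_W\ot e_c)(\sigma_W\ot1_c).
\]
The same equation says that every $e_c$ is a morphism in $\C''$. So these objects are exactly the objects of $\mathcal{Z}(\C'')\simeq\mathcal{Z}(\Chat)$. Morphisms and tensor products agree as well. The two braidings are $\sigma_{X,X'}$ and $e_{X,X'}=\sigma_{X',X}^*$.
\end{proof}

\begin{rmk}\label{rmk:nonrigid}
Rigidity cannot be dropped, even for categories that are complete and closed under complex conjugation. Take $R=\CC$. Let $\T$ be the category of unitary representations of $\ZZ$ that are contained in a direct sum of trivial and regular representations.

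By naturality, a half-braiding of $X\in\T'$ with $\ell^2\ZZ\cong L^2\TT$ is the flip composed with a unitary $u\in B(X)\mathbin{\overline{\ot}}L^\infty\TT$, and $u$ determines the whole half-braiding. By multiplicativity, $u$ is a unitary representation of $\TT$. So $\T'$ is the category of $\ZZ$-graded Hilbert spaces, and every character of $\ZZ$ defines a one-dimensional object of $\T''$. The non-trivial characters do not come from $\T$.

Our argument does not decide whether $\T'\simeq\T'''$ for every non-rigid $\T$.
\end{rmk}

\section{Inclusions with finite index}\label{sec:inclusions}

In this section, we apply Theorem \ref{thm:main} to standard invariants. Let $\N\subset\M$ be a unital inclusion of properly infinite von Neumann algebras with separable predual. It has \textbf{finite index} if there is a normal faithful conditional expectation of $\M$ onto $\N$ whose Kosaki index is a bounded element of $Z(\M)$. By \cite[Thm.\ 6.6]{Gio22}, this holds if and only if the conjugate equations have a solution for the inclusion morphism $\iota:\N\to\M$ and its conjugate $\overline{\iota}:\M\to\N$. No assumption on the centers is needed. See \cite{BDH14} for the bimodule formulation.

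Put $R:=\N\oplus\M$. Regard ${}_\N L^2\M_\M$ and ${}_\M L^2\M_\N$ as $R$-$R$ bimodules. The \textbf{standard invariant} $\C_{\N\subset\M}$ is the full subcategory of $\Bim(R)$ whose objects are $\one$ and the tensor products of these two bimodules. Its \textbf{even part} $\C_\N$ is the full subcategory of $\Bim(\N)$ whose objects are the tensor powers of ${}_\N L^2\M_\N$, including the zeroth power.

\begin{cor}\label{cor:inclusions}
Let $\N\subset\M$ have finite index, with arbitrary depth and arbitrary centers. Let $\C$ be either $\C_{\N\subset\M}\subset\Bim(\N\oplus\M)$ or $\C_\N\subset\Bim(\N)$. Then a bimodule admits a half-braiding with $\C'$ if and only if it is a direct sum of subbimodules of objects of $\C$. In that case the half-braiding is unique, and every bimodule map between two such bimodules commutes with it. In particular, these bimodules form a bicommutant category.
\end{cor}

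\begin{proof}
To a morphism $\alpha:A\to B$ of von Neumann algebras, associate the $A$-$B$ bimodule ${}_\alpha L^2B$. Composition of morphisms then corresponds to Connes fusion in the reverse order, and intertwiners correspond to bimodule maps \cite[App.\ V.B]{Con94}. The morphisms $\iota$ and $\overline{\iota}$ correspond to ${}_\N L^2\M_\M$ and ${}_\M L^2\M_\N$ \cite{Lon90}, \cite{Gio22}. So a solution of the conjugate equations for $\iota$ and $\overline{\iota}$ makes these two bimodules conjugate. Solutions can be tensored, hence $\C$ is rigid.

As $\C$ is a full subcategory, the representation of $\Chat$ is fully faithful. Its essential image consists of the direct sums of subbimodules of objects of $\C$. By Theorem \ref{thm:main}, the same is true of the forgetful functor on $\C''$. For uniqueness, note that the identity map of a bimodule is then a morphism between any two half-braidings on it.
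\end{proof}

\end{document}
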